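# Shock fluctuations and cutoff for the TASEP on the circle with a slow bond

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the totally asymmetric simple exclusion process (TASEP) on a circle of length $N$ with $k$ particles and one slow bond, at the densities where this bond creates a shock. We show that the stationary position of the shock has variance of order $|N-2k|+N^{2/3}$, and we identify its limit laws. This proves, in the totally asymmetric case, the exponents $1/2$ and $1/3$ predicted by Janowsky and Lebowitz in 1992. We also show that cutoff occurs at an explicit time which is linear in $N$, however weak the defect is. Our arguments use periodic last passage percolation and the random extension and time shift method of Schmid and Sly.

*MSC2020:* 60K35, 60J27. *Keywords:* TASEP, slow bond, shock fluctuations, cutoff, last passage percolation.

## 1. Introduction

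A single defect can change the large-scale behavior of a driven particle system. The standard example, introduced by Janowsky and Lebowitz [12], is the exclusion process on a circle with one slow bond. For a range of densities, particles queue behind this bond, and the stationary state splits into a dilute and a dense region separated by a shock. Based on simulations and heuristics, Janowsky and Lebowitz predicted that the shock fluctuates by order $N^{1/2}$, except at half filling, where the order drops to $N^{1/3}$.

In this article, we prove both predictions for the TASEP and describe the crossover between them. We also determine the mixing time to first order. Without the defect, Schmid and Sly [20] showed that the mixing time at positive density has order $N^{3/2}$ and that there is no cutoff. With the defect, we find a linear mixing time and cutoff.

### 1.1. Model and results

Fix $r\in(0,1)$. Set $r_x=r$ if $x\equiv 0 \pmod N$, and $r_x=1$ otherwise. The **TASEP with a slow bond** is the Markov chain $(\eta_t)_{t\ge0}$ on configurations $\eta\in\{0,1\}^{\mathbb Z/N\mathbb Z}$ with $k$ particles, with generator
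$$\mathcal Lf(\eta)=\sum_x r_x\,\eta(x)(1-\eta(x+1))\,[f(\eta^{x,x+1})-f(\eta)].$$
Here $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged. Let $\mu_{N,k}$ be the stationary distribution, for which no formula is known. We set
$$d_N(t)=\max_\eta\|\mathbb P_\eta(\eta_t\in\cdot)-\mu_{N,k}\|_{\rm TV},\qquad t^{N,k}_{\rm mix}(\varepsilon)=\inf\{t:d_N(t)<\varepsilon\}.$$

Our results involve three constants which depend only on $r$. Consider the process on $\mathbb Z$ with one slow bond $(0,1)$, started with particles on all sites $x\le0$. Let $T_n$ be the time of the $n$-th jump across this bond, and let $J=\lim n/T_n$ be the current. Basu, Sidoravicius and Sly [4] proved that $J<1/4$. Set
$$\sigma=\sqrt{1-4J}\in(0,1),\qquad D=\lim_{n\to\infty}\frac{J^2\operatorname{Var}(T_n)}{\sigma n}.$$
The last limit exists and is positive by Proposition 3.3. The two densities which carry current $J$ are $(1\pm\sigma)/2$. Throughout, we assume that the mean density lies between them:
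$$k/N\to\rho\quad\text{with}\quad|1-2\rho|<\sigma. \tag{1.1}$$
Write $M=N-2k$ and $h(x)=\sum_{y=1}^x(1-2\eta(y))$. The function $h$ rises in the dilute region and falls in the dense one. We define the **shock position** $X_N$ as the smallest maximizer of $h$ on $\{0,\dots,N\}$. Its macroscopic location is $x_N=(N+M/\sigma)/2$.

**Theorem 1.1.** *Assume (1.1), let $\eta\sim\mu_{N,k}$, and set $\beta_N=(N/(2J\sigma))^{1/3}$.*

*(i) If $|M|N^{-2/3}\to\infty$, then*
$$\frac{X_N-x_N}{\sqrt{|M|}}\Rightarrow\mathcal N(0,DJ\sigma^{-3}).$$

*(ii) If $M/(2J\sigma\beta_N^2)\to w\in\mathbb R$, then*
$$\frac{\sigma(X_N-x_N)}{J\beta_N}\Rightarrow\max_y\big(\mathcal A_1(y)-y^2+\sqrt{2D}B(y)\big)-\max_y\big(\mathcal A_2(y)-y^2+\sqrt{2D}B(y+w)\big).$$
*Here $\mathcal A_1,\mathcal A_2$ are Airy$_2$ processes, $B$ is a two-sided standard Brownian motion, and the three are independent.*

*In both cases all moments converge. In particular, $\operatorname{Var}(X_N)$ is of order $|N-2k|+N^{2/3}$.*

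The limit in (ii) is not constant. Indeed, given $B$ the two maxima are independent, and the first is unbounded above. Half filling corresponds to $w=0$.

**Theorem 1.2.** *Assume (1.1). For all $\varepsilon\in(0,1)$,*
$$\lim_{N\to\infty}\frac{t^{N,k}_{\rm mix}(\varepsilon)}{N}=\frac{\sigma+\max\big(|1-2\rho|,\sqrt{\sigma^2-(1-2\rho)^2}\big)}{\sigma^2}.$$
*In particular, the cutoff phenomenon occurs.*

At half filling, (1.1) holds for every $r<1$, and the mixing time is $(2/\sigma+o(1))N$.

### 1.2. Related work

Following [12, 13], most rigorous work on the slow bond has concerned the infinite line. Seppäläinen [21] found the hydrodynamic limit in terms of $J$. The inequality $J<1/4$ is due to [4], and Sarkar, Sly and Zhang [19] showed that the transition at $r=1$ has infinite order.

Basu, Sarkar and Sly [3] constructed invariant measures on $\mathbb Z$. They showed that geodesics are pinned to the defect and coalesce there, and that $T_n$ has Gaussian fluctuations. Section 3 gives short proofs of versions of these facts in the form we need. We are not aware of earlier proofs of the shock exponents or of the order of the mixing time on the circle.

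Shocks of the homogeneous TASEP on $\mathbb Z$ have Gaussian fluctuations for product initial data [9]. They have fluctuations of order $t^{1/3}$ for certain deterministic initial data [10]. From Ferrari and Nejjar [10] we take the idea of separating the two sides of a shock by slow decorrelation [6]. On the circle, the two sides remain correlated because the same bond feeds both. This produces the common Brownian motion in Theorem 1.1. The law of each single maximum appears in [5].

For the homogeneous circle at the relaxation scale, see [1, 2]. Our upper bound on the mixing time follows the strategy of [20], which Elboim and Schmid [8] also used to prove cutoff for the open TASEP in the high and low density phases. Formally setting $\sigma=1$ in the square root branch of Theorem 1.2 gives the cutoff time on a closed segment, found by Labbé and Lacoin [14].

### 1.3. Outline of the paper

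In Section 2, we recall the representation by last passage percolation and state the results we quote. Section 3 treats passage times along the slow bond. In Section 4, we show that all geodesics follow the slow bond during a common time window. The upper bound in Theorem 1.2 is proved in Section 5 and the lower bound in Section 6. In Section 7, we use the upper bound to represent the stationary state, and we prove Theorem 1.1.

### 1.4. Open problems

The predictions in [12] also concern partially asymmetric dynamics, which our method does not cover. We locate the shock through the height profile, and we expect the same limit laws for a second class particle. For $|1-2\rho|>\sigma$ no shock is expected, and we conjecture a mixing time of order $N^{3/2}$.

## 2. The TASEP with a slow bond as a periodic LPP model

Constants $c,C>0$ may depend on $r$ and $\rho$, and $N$ is always large. An event holds **with overwhelming probability** if its complement has probability $O(N^{-A})$ for every $A$. We set
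$$m=\frac MN,\qquad \lambda=\frac1{2J}=\frac{2}{1-\sigma^2}>2,\qquad \ell=2\lceil\log^6N\rceil,\qquad\delta=\ell^2\sqrt N.$$

### 2.1. Construction using last passage percolation

Let $\mathbb V=\{(x,s)\in\mathbb Z^2:x+s\text{ even}\}$. A **path** is a sequence of sites with steps $(\pm1,1)$. Its length is the number of steps, and its displacement is the change in $x$. Given weights $(\omega_v)$, let $T(\pi)$ be the sum of the weights on $\pi$, omitting the first site. Let $T(u,v)$ be the maximum over paths from $u$ to $v$, or $-\infty$ if there is none. The letters $a,b,q$ denote even integers, and $\mathbf a=(0,a)$.

In the **periodic environment**, $\omega_{(x,s)}$ is exponential with rate $r_x$. The weights satisfy $\omega_{v+\Pi}=\omega_v$ for $\Pi=(N,M)$ and are otherwise independent. A **translate** always means a translate by a multiple of $\Pi$. The columns $x\in N\mathbb Z$ are called **slow**. The **altitude**
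$$z(x,s)=s-mx$$
is invariant under $\Pi$ and increases by at least $1-|m|$ in each step of a path.

Given an initial configuration $\eta$, let $h_0(x)-h_0(x-1)=1-2\eta(x)$, with $h_0(0)=0$ unless stated otherwise. Set $G(x,s)=0$ for $s\le h_0(x)$. Above this interface, set
$$G(x,s)=\omega_{(x,s)}+\max\big(G(x-1,s-1),G(x+1,s-1)\big).$$
Then $h_t(x)=\max\{s:G(x,s)\le t\}$ is the height function of the TASEP started from $\eta$. This follows from the memoryless property, as in [18] and [20, Lemma 2.1].

A **corner** is a site above the initial interface whose two predecessors are not above it. Tracing the recursion back from $v$ gives a path $\pi$ from a corner $u$ to $v$ with $G(v)=\omega_u+T(\pi)$. We call it the **geodesic** to $v$. The function $G$ is periodic, and
$$G(v)\ge G(u)+T(u,v)\qquad\text{for all $u$ above the initial interface.} \tag{2.1}$$
Hence each subpath of a geodesic has maximal weight among all paths from its first site to a translate of its last site.

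### 2.2. Results on last passage times

Write $\hat T$ for passage times with i.i.d. rate $1$ weights. Write $T^*(a,b)$ for the passage time from $\mathbf a$ to $\mathbf b$ in the **one-column environment**. There the weights are independent, with rate $r$ on $x=0$ and rate $1$ elsewhere. Note that $T_n$ has the law of $\omega_{\mathbf 0}+T^*(0,2n-2)$. Let
$$g(\xi,n)=n+\sqrt{n^2-\xi^2}.$$
By the Cauchy–Schwarz inequality,
$$n\ge p\xi+\tfrac{1-p^2}{2}\,g(\xi,n)\qquad\text{for } |p|\le1. \tag{2.2}$$
Equality holds along the vector $(p,(1+p^2)/2)$, at which $g=1$. We use four known results.

**(I1)** We have $T^*(0,n)/n\to\lambda>2$ along even $n$, almost surely and in $L^1$ [4].

**(I2)** Let $f$ be a function of finitely many independent exponential variables with rates in $[r,1]$. If $f$ is $L$-Lipschitz for the Euclidean norm, then $\mathbb P(|f-\mathbb Ef|\ge yL)\le Ce^{-cy}$. This is a consequence of the Poincaré inequality [15]. Passage times over $n$ steps are $\sqrt n$-Lipschitz.

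**(I3)** We have $\mathbb E\hat T(u,v)\le g(v-u)$, by superadditivity and [18]. For fixed $\gamma<1$ and $v-u=(\xi,n)$ with $|\xi|\le\gamma n$, it follows from [16] that
$$\mathbb P\big(|\hat T(u,v)-g(v-u)|\ge yn^{1/3}\big)\le Ce^{-cy}.$$

**(I4)** Let $\mathbf e=(\sigma,(1+\sigma^2)/2)$, and let $L_1(x,s)=\lambda(s-\sigma x)$ be the tangent to $g$ along $\mathbf e$. For $\tau>0$, set $\beta=(2\lambda\tau)^{1/3}$ and $\nu=\beta^2/(\sigma\lambda^2)$. Let $u$ and $v$ be sites nearest to $\theta\tau\mathbf e+(0,y\nu)$ and $\theta'\tau\mathbf e+(0,y'\nu)$. As $\tau\to\infty$,
$$\beta^{-1}\big(\hat T(u,v)-L_1(v-u)\big)$$
converges in law, locally uniformly on $\{\theta<\theta'\}$, to the directed landscape at $(y,\theta;y',\theta')$ [7]. The limit is continuous. Its restriction to $(y,0;0,1)$ is an Airy$_2$ process minus $y^2$. Here $\beta$ is the Tracy–Widom scale at $\tau\mathbf e$, and $\nu$ is determined by $\partial_n^2g(\tau\mathbf e)=-2\beta/\nu^2$.

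## 3. Last passage times along the slow bond

### 3.1. Cut points

We work first in the one-column environment. An **excursion** is a path between two sites of the slow column which does not visit it in between. Let $T^{\rm ex}(a,b)$ be the largest weight of an excursion from $\mathbf a$ to $\mathbf b$, not counting $\omega_{\mathbf b}$. Let $\bar T$ denote passage times after the weights on the slow column are truncated at a constant $K_0$. Define
$$Y_q=\sup_{a<q<b}\big(T^{\rm ex}(a,b)-\bar T(a,q)-\bar T(q,b)\big).$$

**Lemma 3.1.** *For a suitable $K_0$, we have $\mathbb P(Y_q\ge y)\le Ce^{-c\sqrt y}$ for $y\ge0$. Moreover, for $a<q<b$,*
$$0\le T^*(a,b)-T^*(a,q)-T^*(q,b)\le Y_q^++K_0. \tag{3.1}$$

*Proof.* By (I1) and monotone convergence, there are $n_0$ and $K_0$ with $\mathbb E\bar T(0,n_0)>2n_0$. Superadditivity gives $\mathbb E\bar T(0,n)\ge\lambda_1n-C$ for some $\lambda_1>2$. By (I3), $\mathbb ET^{\rm ex}(a,b)\le2(b-a)$.

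Hence a term of $Y_q$ with $b-a=n$ has mean at most $C-cn$. By (I2), it exceeds $y$ with probability at most $Ce^{-c(y+n)/\sqrt n}\le Ce^{-c\sqrt{y+n}}$. Summing over $a$ and $b$ gives the tail bound.

Undoing the truncation at the two endpoints gives
$$T^*(a,q)+T^*(q,b)\ge\bar T(a,q)+\bar T(q,b)+(\omega_{\mathbf q}-K_0)^++\omega_{\mathbf b}-K_0. \tag{3.2}$$
So an excursion which passes over $\mathbf q$ can be replaced by a path through $\mathbf q$ at a loss of at most $Y_q+K_0-(\omega_{\mathbf q}-K_0)^+$. This proves (3.1). ∎

The variable $Y_q$ depends on $\omega_{\mathbf q}$ only through $\min(\omega_{\mathbf q},K_0)$. Fix $K>K_0$ such that
$$\mathbb P(Y_q<K-2K_0\mid\omega_{\mathbf q}>K_0)\ge\tfrac12. \tag{3.3}$$
Let $Y_q^\ell$ be the supremum defining $Y_q$, restricted to $q-\ell\le a$ and $b\le q+\ell$. We call $q$ a **cut** if $\omega_{\mathbf q}>K$ and $Y_q^\ell<K-2K_0$. The next lemma follows from (3.2), (3.3) and the definition.

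**Lemma 3.2.** *If $q$ is a cut, every excursion of length at most $\ell$ which passes over $\mathbf q$ is strictly lighter than some path through $\mathbf q$ with the same endpoints. The event that $q$ is a cut has probability at least $e^{-rK}/2$. It depends only on the weights on paths from $(0,q-\ell)$ to $(0,q+\ell)$, and on slow weights only through $\min(\omega,K)$.*

In particular, cuts are also defined in the periodic environment.

### 3.2. An invariance principle

Set $W(a)=T^*(0,a)-\lambda a$ for $a\ge0$, with real arguments rounded to even integers.

**Proposition 3.3.** *We have $|\mathbb EW(n)|\le C$, and $\operatorname{Var}W(n)/n$ converges to a positive limit, which we write as $2\sigma\lambda^2D$. The process $(n^{-1/2}W(n\theta))_{\theta\ge0}$ converges in law, locally uniformly, to a Brownian motion with this variance. Moreover,*
$$\mathbb P\Big(\max_{0\le a\le b\le n}|T^*(a,b)-\lambda(b-a)|\ge y\sqrt n\Big)\le Ce^{-cy}. \tag{3.4}$$

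*Proof.* By (3.1), $\mathbb ET^*(0,n)$ is superadditive and $\mathbb ET^*(0,n)+C$ is subadditive. This gives the bound on the mean.

Let $V(n)=\operatorname{Var}W(n)$, which is at most $Cn$ by (I2). Passage times over disjoint intervals are independent, and the error in (3.1) is bounded in $L^2$. Hence
$$V(n+n')\le V(n)+V(n')+C\sqrt{n+n'},$$
and $V(n)/n$ converges by Hammersley's subadditive theorem [11].

For positivity, orthogonality gives $V(n)\ge\sum_{0<q<n}\operatorname{Var}\mathbb E[W(n)\mid\omega_{\mathbf q}]$. The derivative of this conditional expectation in $\omega_{\mathbf q}$ is the conditional probability that the maximizing path visits $\mathbf q$. By (3.2) and (3.3), it is at least $1/2$ when $\omega_{\mathbf q}>K$. So each term is at least $e^{-rK}/(4r^2)$.

Now split $[0,Cn]$ into blocks of even length $n^{3/5}+O(1)$. The centered passage times across the blocks are i.i.d., and their normalized fourth moments are bounded by (I2). Their partial sums therefore obey the invariance principle. By (3.1), the bound on the mean and (I2), these sums approximate $W$ uniformly within $n^{2/5+o(1)}$, with probability tending to one.

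Finally, this convergence and (3.1) show that the maximum in (3.4) is tight at scale $\sqrt n$. The maximum is $\sqrt n$-Lipschitz, so (I2) gives (3.4). ∎

### 3.3. A good event for the periodic environment

Couple the periodic and the one-column environment so that they agree on $|x|\le\ell$ and are otherwise independent. Let $\Lambda=\{v:|z(v)|\le N\ell^2\}$. Call a path **free** if it visits no slow column, except possibly at its endpoints. Fix $\gamma$ with $2\sigma/(1+\sigma^2)<\gamma<1$. Let $\mathcal G$ be the event that the following hold in $\Lambda$.

- **(G1)** All weights are at most $\ell$.
- **(G2)** Each free path with displacement $\xi$ and length $n$ has weight at most $g(\xi,n)+\ell^{1/3}\sqrt n$.
- **(G3)** For $a<b$, we have $|T^*(a,b)-\lambda(b-a)|\le\ell^{1/3}\sqrt{b-a}$. The maximizing path has only excursions of length at most $\ell$. The middle term of (3.1) is at most $\ell$.
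- **(G4)** If $v-u=(\xi,n)$ with $|\xi|\le\gamma n$, then $T(u,v)\ge g(\xi,n)-\ell^3n^{1/3}$.
- **(G5)** Each subinterval of $[0,N\ell^2]$ of length $\ell^2$ contains a cut.

**Lemma 3.4.** *The event $\mathcal G$ holds with overwhelming probability.*

*Proof.* There are polynomially many sites in $\Lambda$ up to translation, so we may use union bounds. Item (G1) is immediate. The weights strictly between two neighboring slow columns are i.i.d., so (G2) follows from (I2) and (I3).

The first and last claims in (G3) follow from (I2), Proposition 3.3 and Lemma 3.1. An excursion of length $n>\ell$ has weight at most $(2+o(1))n$, whereas $T^*$ between its endpoints is at least $(\lambda-o(1))n$. This gives the second claim.

For $n\le N/2$, the weights on paths from $u$ to $v$ are independent and dominate rate $1$ weights, so (G4) follows from (I3). For larger $n$, concatenate $O(\ell^2)$ such pieces along the straight segment. Item (G5) follows from Lemma 3.2, since an interval of length $\ell^2$ contains $c\ell$ independent trials. ∎

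Applying (G4) to vertical segments shows that, on $\mathcal G$, the sites $(x,h_t(x)+2)$ and their geodesics lie in $\Lambda$ for all $t\le N\ell$ and all initial configurations.

## 4. Coalescence of geodesics in periodic environments

All statements in this section are deterministic on $\mathcal G$.

### 4.1. The cost of a path

For a path $\pi$ from $u$ to $v$, define
$$\operatorname{cost}(\pi)=z(v)-z(u)-T(\pi)/\lambda.$$
The cost is additive under concatenation. A geodesic minimizes it among paths from its first site to translates of its last site.

Let $\varphi(\xi)=\sigma|\xi|-m\xi$. For $x,y\in[0,N]$, set
$$f_{\rm in}(y)=\min(\varphi(-y),\varphi(N-y)),\qquad f_{\rm out}(x)=\min(\varphi(x),\varphi(x-N)),$$
and extend both functions periodically. They will be the costs of reaching and of leaving a slow column. They attain their common maximum
$$H=\frac{(\sigma^2-m^2)N}{2\sigma}$$
at $y_N=N-x_N$ and at $x_N$, respectively. Define
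$$t_1=\frac{\sigma+\sqrt{\sigma^2-m^2}}{\sigma^2},\qquad t_2=\frac{\sigma+|m|}{\sigma^2},\qquad t_*=\max(t_1,t_2).$$
Then $t_*$ converges to the constant in Theorem 1.2. Since $\varphi(\xi)\ge(\sigma-|m|)|\xi|$,
$$\varphi(\xi)\le H+O(\delta)\quad\text{implies}\quad|\xi|/\sigma\le t_2N/2+O(\delta). \tag{4.1}$$
If a path visits a slow column, we split it at its first and last such visits into $\pi_{\rm in},\pi_{\rm mid},\pi_{\rm out}$.

**Lemma 4.1.** *Let $\pi$ be a path in $\Lambda$ from column $y$ to column $x$.*

*(a) If $\pi$ is free with displacement $\xi$, then for all $|p|\le1$,*
$$\operatorname{cost}(\pi)\ge(p-m)\xi+\tfrac{\sigma^2-p^2}2T(\pi)-\delta. \tag{4.2}$$
*In particular, $\operatorname{cost}(\pi)\ge\varphi(\xi)-\delta$.*

*(b) Suppose that $\pi$ starts and ends on one slow column, at altitudes $a$ and $b$, and visits no other slow column. Then $T(\pi)\le T^*(a,b)$, with strict inequality if $\pi$ has an excursion longer than $\ell$. The value $T^*(a,b)$ is attained by such a path.*

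*(c) If $\pi$ visits a slow column, then*
$$\operatorname{cost}(\pi_{\rm in})\ge f_{\rm in}(y)-\delta,\qquad\operatorname{cost}(\pi_{\rm mid})\ge-\delta,\qquad\operatorname{cost}(\pi_{\rm out})\ge f_{\rm out}(x)-\delta.$$
*If it visits two different slow columns, then $\operatorname{cost}(\pi_{\rm mid})\ge cN$.*

*(d) Let $p_1=m/(\sigma t_1)$, so that $|p_1|\le\sigma-c$. If $\pi$ visits no slow column, then*
$$\operatorname{cost}(\pi)\ge f_{\rm in}(y)+f_{\rm out}(x)+\tfrac{\sigma^2-p_1^2}2\,(T(\pi)-t_1N)-\delta.$$

*Proof.* Part (a) follows from (G2) and (2.2). For its last claim, take $p=\sigma\operatorname{sgn}\xi$.

For (b), translate to the column $x=0$. An excursion of length at most $\ell$ sees only weights of the one-column environment. A longer one is strictly lighter than $T^*$ between its endpoints, by (G2) and (G3). Superadditivity gives the inequality. By (G3), the path attaining $T^*(a,b)$ stays in $|x|\le\ell$, so it has the same weight in the periodic environment.

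For (c), the paths $\pi_{\rm in}$ and $\pi_{\rm out}$ are free. The path $\pi_{\rm mid}$ consists of $j\ge0$ free crossings between neighboring slow columns and $j+1$ paths as in (b). Each crossing costs at least $(\sigma-|m|)N-\delta$. Each of the other pieces costs at least $-\delta$, by (G3).

For (d), assume $x,y\in(0,N)$ and use (4.2) with $p=p_1$. Since $|p_1|\le\sigma$, the function $f_{\rm out}(x)-(p_1-m)x$ is maximal at $x_N$, and $f_{\rm in}(y)+(p_1-m)y$ is maximal at $y_N$. As $x_N-y_N=mN/\sigma$, we get
$$\operatorname{cost}(\pi)-f_{\rm in}(y)-f_{\rm out}(x)\ge\tfrac{\sigma^2-p_1^2}2T(\pi)+\big(\tfrac{p_1m}\sigma-\sigma\big)N-\delta.$$
To conclude, note that $t_1$ is the larger root of
$$\psi(\theta)=\frac{\sigma^2\theta}2+\frac{m^2}{2\sigma^2\theta}-\sigma, \tag{4.3}$$
and that $\psi(t_1)=\frac{\sigma^2-p_1^2}2t_1+\frac{p_1m}\sigma-\sigma$. ∎

**Lemma 4.2.** *Let $u,v\in\Lambda$ lie in columns $y$ and $x$. Let $\xi_1,\xi_2$ be displacements attaining $f_{\rm in}(y)$ and $f_{\rm out}(x)$. If*
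$$z(v)-z(u)\ge f_{\rm in}(y)+f_{\rm out}(x)+\frac{|\xi_1|+|\xi_2|}{\sigma\lambda}+4,$$
*then some path from $u$ to a translate of $v$ has cost at most $f_{\rm in}(y)+f_{\rm out}(x)+4\delta$.*

*Proof.* Go from $u$ to a slow column with displacement $\xi_1$ in $\frac{1+\sigma^2}{2\sigma}|\xi_1|$ steps, rounded up to the correct parity. The altitude increases by at most $\varphi(\xi_1)+|\xi_1|/(\sigma\lambda)+2$. By (G4), this can be done with weight at least $|\xi_1|/\sigma-\delta$. Construct the last piece, with displacement $\xi_2$, in the same way. By assumption, it starts at an altitude no lower than the end of the first piece. Join the two pieces using Lemma 4.1(b) and (G3). ∎

### 4.2. Geodesics follow the slow bond

**Proposition 4.3.** *Fix $\varepsilon>0$. Take any initial configuration and any $v\in\Lambda$ with $G(v)\ge(t_*+\varepsilon)N$. Then the geodesic $\pi$ to $v$ visits exactly one slow column, and all its excursions have length at most $\ell$. Moreover, uniformly in these choices,*
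$$T(\pi_{\rm in}),\ T(\pi_{\rm out})\le t_2N/2+o(N).$$

*Proof.* Let $\pi$ run from the corner $u$ in column $y$ to $v$ in column $x$. Since $T(\pi)\ge G(v)-\ell$, parts (c) and (d) of Lemma 4.1 give
$$\operatorname{cost}(\pi)\ge f_{\rm in}(y)+f_{\rm out}(x)-3\delta. \tag{4.4}$$
We have $z(v)-z(u)=\operatorname{cost}(\pi)+T(\pi)/\lambda$ and $t_*\ge t_2$. By (4.1), Lemma 4.2 therefore applies. Hence $\operatorname{cost}(\pi)\le f_{\rm in}(y)+f_{\rm out}(x)+4\delta$.

By Lemma 4.1(d), the geodesic must visit a slow column, and by (c) it visits only one. The bound on excursions follows from (b).

Let $\xi$ be the displacement of $\pi_{\rm in}$. By (a) and (c),
$$\varphi(\xi)-\delta\le\operatorname{cost}(\pi_{\rm in})\le f_{\rm in}(y)+O(\delta)\le\min(\varphi(\xi),H)+O(\delta).$$
Thus (4.1) applies to $\xi$. Using (4.2) with $p=(\sigma-N^{-1/4})\operatorname{sgn}\xi$, we obtain
$$\big(\sigma-\tfrac12N^{-1/4}\big)T(\pi_{\rm in})\le|\xi|+O(N^{1/4}\delta).$$
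This gives the bound for $\pi_{\rm in}$. The same argument applies to $\pi_{\rm out}$. ∎

**Corollary 4.4.** *Let $z_0$ be the minimum of $z(u)+f_{\rm in}(y)$ over corners $u=(y,s)$. For $(t_*+\varepsilon)N\le t\le N\ell$ and all $x$,*
$$h_t(x)-mx=z_0+t/\lambda+f_{\rm out}(x)+O(\delta). \tag{4.5}$$
*Consequently, under $\mu_{N,k}$ and with overwhelming probability,*
$$\max_{0\le x\le N}|h(x)-mx-f_{\rm out}(x)|\le C\delta. \tag{4.6}$$

*Proof.* The lower bound is (4.4) for the geodesic to $(x,h_t(x)+2)$. For the upper bound, apply Lemma 4.2 from a minimizing corner to a site of column $x$ at altitude $z_0+t/\lambda+f_{\rm out}(x)+5\delta+O(1)$. The resulting path has weight larger than $t$. Starting from $\mu_{N,k}$ gives (4.6). ∎

## 5. The upper bound on the mixing time in Theorem 1.2

### 5.1. Strategy for the proof

By Proposition 4.3, all relevant geodesics pass through the same cuts. Two processes driven by the same environment therefore agree up to a time shift, which can be of order $N$.

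As in [20], we remove this shift in two steps. We first insert a random number of rows into one environment. Here the number is chosen by a stopping rule, which leaves only a polylogarithmic shift. We then absorb the remainder in the exponential weights at the cuts. This is the Mermin–Wagner step of [20], and the memoryless property reduces it to a statement about the Gamma law.

Fix $\varepsilon>0$ and two initial configurations $\eta$ and $\zeta$. Set
$$t=(t_*+3\varepsilon)N,\qquad t_0=(t_2/2+\varepsilon)N.$$

### 5.2. A random extension of the environment

Let $\omega$ and $\omega^+$ be independent periodic environments. Let $S^\eta$ be the smallest $a$ with $G(\mathbf a)>t_0$, for the process started from $\eta$ in $\omega$. Define
$$\omega^\eta_v=\begin{cases}\omega_v&\text{if }z(v)\le S^\eta,\\ \omega^+_{v-(0,S^\eta)}&\text{otherwise.}\end{cases}$$
The event $\{S^\eta=a\}$ depends only on weights of altitude at most $a$. Hence $\omega^\eta$ is again a periodic environment. Define $S^\zeta$ and $\omega^\zeta$ in the same way. One of these two environments arises from the other by inserting $|S^\eta-S^\zeta|$ rows.

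We drive the two processes by $\omega^\eta$ and $\omega^\zeta$, with growth times $G^\eta$ and $G^\zeta$. Let $q_1<\dots<q_n$ be the cuts of $\omega^+$ in $(2\ell,\sqrt N]$. By Lemma 3.2, each $S^\eta+q_i$ is a cut of $\omega^\eta$.

**Lemma 5.1.** *Suppose that $\mathcal G$ holds for $\omega^\eta$. Then $n\ge\sqrt N/(2\ell^2)$. For every $x$, the geodesic to $(x,h_t(x)+2)$ visits the same slow column at all the altitudes $S^\eta+q_i$. Moreover,*
$$t_0<G^\eta(0,S^\eta+q_1)\le t_0+\ell^4.$$

*Proof.* By (G5), the bound on $n$ holds and $q_1\le2\ell^2$. By Proposition 4.3, the geodesic first visits its slow column at a site with $G^\eta<t_0$. It last visits this column at a site with $G^\eta>t_0+\varepsilon N$.

Its excursions have length at most $\ell$. So it visits the column at an altitude in $[S^\eta-\ell,S^\eta)$, where $G^\eta\le t_0$. By (G1), any later visit at altitude $b$ satisfies
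$$G^\eta(\mathbf b)\le t_0+\ell(b-S^\eta+\ell).$$
The last visit is therefore above altitude $S^\eta+\sqrt N$. By Lemma 3.2, the geodesic passes through every cut in between. The last display now gives the upper bound, and the lower bound holds by the definition of $S^\eta$. ∎

### 5.3. The time shift

Let
$$\Gamma=\sum_{i=1}^n(\omega^+_{\mathbf q_i}-K).$$
Let $\mathcal H$ be the $\sigma$-field generated by $\omega$ and by the environment obtained from $\omega^+$ by lowering the weights at the $\mathbf q_i$ and their translates to $K$. The cuts depend on slow weights only through $\min(\omega^+,K)$. So they are $\mathcal H$-measurable, and given $\mathcal H$ the variable $\Gamma$ is a sum of $n$ independent exponentials of rate $r$.

Write $T^+$ for passage times in $\omega^+$. When $n\ge1$, define
$$U^\eta=G^\eta(0,S^\eta+q_1)+\sum_{i=2}^nT^+(\mathbf q_{i-1},\mathbf q_i)-\Gamma,$$
and define $U^\zeta$ similarly. Altitude increases along paths, so each of the $n$ passage times involves exactly one of the weights in $\Gamma$, namely the one at its endpoint. Hence $U^\eta$ and $U^\zeta$ are $\mathcal H$-measurable.

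Finally, let $G^+(v)=\max_jT^+(\mathbf q_n+j\Pi,v)$. Let $F(\theta)$ be the configuration encoded by the height function $x\mapsto\max\{s:G^+(x,s)\le\theta\}$. The map $F$ is $\mathcal H$-measurable as well. When $n=0$, define these objects arbitrarily.

*Proof of the upper bound in Theorem 1.2.* Suppose that $\mathcal G$ holds for both environments. By Lemma 5.1, $G^\eta(0,S^\eta+q_n)=U^\eta+\Gamma$. By (2.1),
$$G^\eta(v)\ge U^\eta+\Gamma+G^+(v-(0,S^\eta))$$
for all $v$. By Lemma 5.1, equality holds at the sites $(x,h_t(x)+2)$. Both sides are nondecreasing along columns, so they define the same interface at time $t$. Thus
$$\eta_t=F(t-U^\eta-\Gamma),\qquad\zeta_t=F(t-U^\zeta-\Gamma),\qquad|U^\eta-U^\zeta|\le\ell^4.$$

The conditional density of $\Gamma$ is unimodal and bounded by $C/\sqrt n$. Shifting it by $\Delta$ therefore changes it by at most $C|\Delta|/\sqrt n$ in total variation. Conditioning on $\mathcal H$, we obtain
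$$\|\mathbb P(\eta_t\in\cdot)-\mathbb P(\zeta_t\in\cdot)\|_{\rm TV}\le C\,\mathbb P(\mathcal G^c)+C\ell^5N^{-1/4}\le N^{-1/5},$$
uniformly in $\eta$ and $\zeta$. Hence $d_N((t_*+3\varepsilon)N)\to0$. ∎

The maximal distance between two starting points is submultiplicative in time [17]. So we also have
$$d_N(N\ell)=O(N^{-A})\quad\text{for every }A. \tag{5.1}$$

## 6. The lower bound on the mixing time in Theorem 1.2

We start from a block of $k$ consecutive particles whose front is at $y$. Up to translation there is then a single corner $u$, which lies in column $y$. We show that on $\mathcal G$ the configuration violates (4.6) shortly before time $t_*N$. Set
$$\Psi_t(x)=h_t(x)-mx-z(u)-t/\lambda.$$
It suffices to find $x$ with $|\Psi_t(x)-\Psi_t(0)-f_{\rm out}(x)|\ge cN$, where $c$ may now depend on $\varepsilon$. The geodesic $\pi$ to $(x,h_t(x)+2)$ satisfies
$$T(\pi)\ge t-\ell,\qquad\Psi_t(x)\ge\operatorname{cost}(\pi)+(T(\pi)-t)/\lambda-2. \tag{6.1}$$

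*Proof of the lower bound in Theorem 1.2.* Since $d_N$ is nonincreasing, it suffices to treat the following two times for all small $\varepsilon>0$.

**The time $t=(t_1-\varepsilon)N$.** Take $y=\lfloor y_N\rfloor$ and $x=\lfloor x_N\rfloor$. By (6.1) and Lemma 4.1(c), $\Psi_t(0)\ge H-O(\delta)$.

Let $\xi=x-y=mN/\sigma+O(1)$ and $\tau=t+\delta$. For small $\varepsilon$ we have $|\xi|/\tau<\sigma$. By (G4), some path from $u$ with displacement $\xi$ and length $\tau/2+\xi^2/(2\tau)+O(1)$ has weight larger than $t$. Hence, with $\psi$ from (4.3),
$$\Psi_t(x)\le\frac{\sigma^2t}2+\frac{\xi^2}{2t}-m\xi+O(\delta)=2H+N\psi(t_1-\varepsilon)+O(\delta).$$
We have $\psi(t_1)=0$ and $\psi'(t_1)=(\sigma^2-p_1^2)/2\ge c$. So $\Psi_t(x)-\Psi_t(0)\le f_{\rm out}(x)-cN$.

**The time $t=(t_2-\varepsilon)N$, when $\lim t_2>\lim t_1$.** By particle–hole symmetry, assume $m>0$. Choose $\varepsilon$ so small that $t\ge(t_1+\varepsilon)N$ and $t\ge(t_2/2+\varepsilon)N$. Take
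$$y=\lfloor y_N+\sigma\varepsilon N/4\rfloor,\qquad x=\lfloor x_N-\sigma\varepsilon N/4\rfloor.$$
Both $f_{\rm in}(y)$ and $f_{\rm out}(x)$ are then attained by moving to the right. The total displacement of these two moves is
$$\xi=N-y+x=\sigma t+\sigma\varepsilon N/2+O(1),$$
and $f_{\rm in}(y)+f_{\rm out}(x)=(\sigma-m)\xi$.

Lemma 4.2 gives $\Psi_t(0)\le f_{\rm in}(y)+O(\delta)$, as in the proof of Corollary 4.4. It remains to show that
$$\Psi_t(x)\ge(\sigma-m)\xi+cN. \tag{6.2}$$
If the geodesic $\pi$ visits no slow column, or two different ones, this follows from (6.1) and Lemma 4.1. It also follows if $\pi_{\rm in}$ or $\pi_{\rm out}$ has negative displacement, because the corresponding value of $\varphi$ exceeds the minimum by $cN$.

In the remaining case, apply (4.2) to $\pi_{\rm in}$ and $\pi_{\rm out}$ with some $p\in(\sigma,1)$. Together with $\operatorname{cost}(\pi_{\rm mid})\ge-\delta$ and (6.1), this gives
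$$\Psi_t(x)\ge(p-m)\xi+\tfrac{1-p^2}2T(\pi)-\tfrac t\lambda-O(\delta)\ge(\sigma-m)\xi+(p-\sigma)\big(\xi-\tfrac{p+\sigma}2t\big)-O(\delta).$$
Choosing $p$ close to $\sigma$ proves (6.2). ∎

## 7. The fluctuations of the shock in Theorem 1.1

By (5.1), we may replace $\mu_{N,k}$ by the law at time $t=N\ell$ from any initial configuration. Since $|X_N|\le N$, this does not affect the moment asymptotics either.

We start with particles on $\{-k+1,\dots,0\}$ and normalize $h_0(0)=-2$. The corners are then the translates of $\mathbf 0$. On $\mathcal G$, parts (b) and (c) of Lemma 4.1 give
$$G(\mathbf a)=\omega_{\mathbf 0}+\lambda a+W(a)\qquad\text{for }0\le a\le N\ell^2. \tag{7.1}$$

### 7.1. Reduction to two last passage problems

Define
$$v_*=(x_N,\ t/\lambda+\sigma x_N),\qquad\mathcal W=\{v\in\mathbb V:\|v-v_*\|_\infty\le N^{3/5}\}.$$
Recall $L_1(x,s)=\lambda(s-\sigma x)$, and set $L_2(x,s)=\lambda(s-M-\sigma(N-x))$. Both functions equal $t$ at $v_*$.

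**Lemma 7.1.** *On $\mathcal G$, suppose that $|y_1-y_2|\le N^{0.55}$ and that $|G(v)-\max_i(L_i(v)+y_i)|\le e$ for all $v\in\mathcal W$. Then*
$$\Big|X_N-x_N-\frac{y_1-y_2}{2\sigma\lambda}\Big|\le C(e+1).$$

*Proof.* By (4.5), $|X_N-x_N|=O(\delta)$. By the same estimate, the sites $(x,h_t(x))$ and $(x,h_t(x)+2)$ lie in $\mathcal W$ when $|x-x_N|\le N^{3/5}/2$. For these $x$, the inequalities $G(x,h_t(x))\le t<G(x,h_t(x)+2)$ show that $h_t(x)$ is within $e/\lambda+2$ of
$$\min\Big(\frac{t-y_1}\lambda+\sigma x,\ \frac{t-y_2}\lambda+M+\sigma(N-x)\Big).$$
This function has slopes $\pm\sigma$. Its peak is at $x_N+(y_1-y_2)/(2\sigma\lambda)$, which lies in the same range of $x$. Comparing $h_t(X_N)$ with the value of $h_t$ next to the peak gives the claim. ∎

Let $\tau_1=x_N/\sigma$ and $\tau_2=(N-x_N)/\sigma$. Let $a_i$ be an even integer nearest to $(t-\tau_i)/\lambda$. Then $v_*=\mathbf a_1+\tau_1\mathbf e+O(1)$, and $v_*$ is reached from $\mathbf a_2+\Pi$ along the mirror image of $\mathbf e$. Note that
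$$a_2-a_1=\frac M{\sigma^2\lambda}+O(1). \tag{7.2}$$

We define the remaining objects for the left side, $i=1$. Those for $i=2$ are their mirror images, with starting points $\mathbf a+\Pi$ and with $L_2$ in place of $L_1$.

Extend the weights in $0<x<N$ by fresh variables to an i.i.d. rate $1$ environment, with passage times $\hat T$. Set
$$\Phi_1(u,v)=\hat T(u,v)-L_1(v)+L_1(u).$$
Let $u^\pm$ be a site nearest to $u\pm N^{19/20}\mathbf e$. Define $Q_1(a)$ like $\Phi_1(\mathbf a^+,v_*^-)$, but using only paths in the strip $\ell<x<x_N$. The processes $W$, $Q_1$ and $Q_2$ use disjoint sets of weights, so they are independent. For $R\ge0$, set
$$\Delta_1(a)=W(a)-W(a_1)+\Phi_1(\mathbf a,v_*^+),\qquad\Xi_1=\max_{a\ge0}\Delta_1(a),$$
$$\Xi_1^R=\max_{|a-a_1|\le RN^{2/3}}\big(W(a)-W(a_1)+Q_1(a)\big).$$

**Lemma 7.2.** *Fix $R\ge0$ and let $\delta'=N^{0.32}$. With overwhelming probability, $Q_1(a)=\Phi_1(\mathbf a^+,v_*^-)$ for all $|a-a_1|\le RN^{2/3}$, the same holds for $i=2$, and for all $v\in\mathcal W$,*
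$$\max_i\big(L_i(v)+W(a_i)+\Xi_i^R\big)-2\delta'\le G(v)\le\max_i\big(L_i(v)+W(a_i)+\Xi_i\big)+2\delta'.$$

*Proof.* We work on $\mathcal G$. By (I2) and (I3), we may also assume that the bounds in (G2) and (G4) hold for $\hat T$ between all sites within distance $N\ell^2$ of the origin.

By (2.2), $g(\xi,n)\le\lambda(n-\sigma|\xi|)$. A path from $\mathbf a^+$ to $v_*^-$ which leaves the strip must backtrack horizontally by order $N^{19/20}$. Its weight is therefore at most $L_1(v_*^--\mathbf a^+)-cN^{19/20}$. Since $\Phi_1(\mathbf a^+,v_*^-)\ge-\delta$, such a path is not maximal. This proves the first claim.

Suppose next that $v-u=N^{19/20}\mathbf e+O(N^{3/5})$. Taylor's formula gives $g(v-u)\ge L_1(v-u)-CN^{1/4}$. Since $19/60<0.32$, it follows that
$$T(u,v),\ \hat T(u,v)\ge L_1(v-u)-\delta'. \tag{7.3}$$

For the lower bound on $G(v)$, use (7.1) and a path through $\mathbf a$, $\mathbf a^+$, $v_*^-$ and $v$. Apply (7.3) to its first and last pieces.

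For the upper bound, suppose that the geodesic to $v$ last visits a slow column at $\mathbf a$. The other case, where it does so at $\mathbf a+\Pi$, is symmetric. Then $G(v)\le G(\mathbf a)+\hat T(\mathbf a,v)$. Superadditivity and (7.3) give $\Phi_1(\mathbf a,v)\le\Phi_1(\mathbf a,v_*^+)+\delta'$, and (7.1) completes the proof. ∎

### 7.2. Localization of the last visit

**Lemma 7.3.** *There are constants $c_1,c,C>0$ and an event $\mathcal G'$ of overwhelming probability with the following property. For each integer $R\ge0$, all sufficiently large $N$ and all $y\ge0$,*
$$\mathbb P\Big(\mathcal G',\ \max_{|a-a_i|\ge RN^{2/3}}\Delta_i(a)\ge(y-c_1R^2)N^{1/3}\Big)\le Ce^{-c\sqrt{y+R^2}}.$$

*Proof.* Take $i=1$, and let $\mathcal G'$ be the event used in the proof of Lemma 7.2. The function $a\mapsto(g-L_1)(v_*^+-\mathbf a)$ is concave. It attains its maximum $0$ at $a_1+O(1)$, and near this point its second derivative is of order $-1/N$. Thus, on $\mathcal G'$, we have $\Delta_1(a)\le-cN^{3/5}+O(\delta)$ whenever $|a-a_1|\ge N^{4/5}$. These $a$ can be ignored.

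Let $I$ be an interval of length at most $N^{2/3}$ within distance $N^{4/5}$ of $a_1$. We claim that
$$\mathbb P\Big(\max_{a\in I}\big(\hat T(\mathbf a,v_*^+)-g(v_*^+-\mathbf a)\big)\ge yN^{1/3}\Big)\le Ce^{-cy}. \tag{7.4}$$
We extend the path backwards, as in [4] and the appendix of [20]. Fix $b\in I$ and let $u=2\mathbf b-v_*^+$. By Taylor's formula,
$$g(\mathbf a-u)+g(v_*^+-\mathbf a)\ge g(v_*^+-u)-CN^{1/3}\qquad\text{for }a\in I.$$
The event that $a$ is the largest point of $I$ satisfying the inequality in (7.4) depends only on weights with $s>a$. It is therefore independent of $\hat T(u,\mathbf a)$. By (I3), $\hat T(u,\mathbf a)\ge g(\mathbf a-u)-CN^{1/3}$ with probability at least $1/2$. Hence the probability in (7.4) is at most
$$2\,\mathbb P\big(\hat T(u,v_*^+)\ge g(v_*^+-u)+(y-2C)N^{1/3}\big),$$
and (I3) proves the claim.

Now consider $jN^{2/3}\le|a-a_1|<(j+1)N^{2/3}$. For a suitable $c_1>0$, the concave function above is at most $-2c_1j^2N^{1/3}$ on this set. By (3.4) and (G3), the maximum of $|W(a)-W(a_1)|$ over it has exponential tails on $\mathcal G'$ at scale $\sqrt{j+1}\,N^{1/3}$. Together with (7.4), this bounds the probability that $\mathcal G'$ holds and $\Delta_1$ exceeds $(y-c_1j^2)N^{1/3}$ on this set by
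$$C\exp\big(-c(y+j^2)/\sqrt{j+1}\big).$$
Summing over $j\ge R$ concludes the proof. ∎

### 7.3. The limit laws

*Proof of Theorem 1.1.* Apply Lemma 7.1 with $y_i=W(a_i)$ and Lemma 7.2 with $R=0$. With overwhelming probability,
$$\Big|X_N-x_N-\frac{W(a_1)-W(a_2)}{2\sigma\lambda}\Big|\le C\sum_i\big(\max(\Xi_i,0)+|Q_i(a_i)|\big)+C\delta'. \tag{7.5}$$
On an event of overwhelming probability, the right-hand side divided by $N^{1/3}$ has bounded moments of every order. This follows from Lemma 7.3 for $\Xi_i$, and from Lemma 7.2 and (I3) for $Q_i(a_i)$.

By (7.2), (3.4) and (G3), the same is true of $(W(a_1)-W(a_2))/(\sqrt{|M|}+N^{1/3})$. Hence all moments of $(X_N-x_N)/(\sqrt{|M|}+N^{1/3})$ are bounded. It remains to prove convergence in law.

In case (i), the right-hand side of (7.5) is $o(\sqrt{|M|})$ in probability. By Proposition 3.3, (G3) and (7.2), the limit is a centered Gaussian with variance
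$$\frac1{4\sigma^2\lambda^2}\cdot2\sigma\lambda^2D\cdot\frac1{\sigma^2\lambda}=\frac{DJ}{\sigma^3}.$$

In case (ii), we have $\tau_i\sim N/(2\sigma)$. So both sides have asymptotically the scales $\beta=\beta_N$ and $\nu=\beta_N^2/(\sigma\lambda^2)$ of (I4). By (7.2), $(a_2-a_1)/\nu\to w$.

In the coordinates of (I4), centered at $\mathbf a_1$, the pairs $(\mathbf a,v_*^+)$ and $(\mathbf a^+,v_*^-)$ differ by $o(1)$. As the limit is continuous, (I4) and Lemma 7.2 give, for fixed $R$,
$$N^{-1/3}\max_{|a-a_1|\le RN^{2/3}}|\Phi_1(\mathbf a,v_*^+)-Q_1(a)|\to0$$
in probability. The same holds for $i=2$. Since $\Delta_i(a_i)/N^{1/3}$ is tight by (I3), Lemma 7.3 yields, for every $\varepsilon>0$,
$$\lim_{R\to\infty}\limsup_{N\to\infty}\mathbb P\big(|\Xi_i-\Xi_i^R|>\varepsilon N^{1/3}\big)=0.$$
We now use Lemmas 7.1 and 7.2 with $y_i=W(a_i)+\Xi_i^R$. They show that
$$\frac{2\sigma\lambda(X_N-x_N)}{\beta_N}-\frac{\Xi_1^R-\big(W(a_2)-W(a_1)+\Xi_2^R\big)}{\beta_N} \tag{7.6}$$
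tends to zero in probability as $N\to\infty$ and then $R\to\infty$.

Finally, by (I4), Proposition 3.3 and (G3), we have locally uniformly in $y$
$$\frac{Q_i(a_i+y\nu)}{\beta_N}\Rightarrow\mathcal A_i(y)-y^2,\qquad\frac{W(a_1+y\nu)-W(a_1)}{\beta_N}\Rightarrow\sqrt{2D}\,B(y).$$
The three processes are independent, so the convergence is joint. The second fraction in (7.6) therefore converges to the difference of maxima in (ii), each restricted to an interval of length proportional to $R$. Letting $R\to\infty$ and using $2\sigma\lambda=\sigma/J$ proves (ii).

Every sequence $k(N)$ satisfying (1.1) has a subsequence covered by (i) or (ii), and all the limits have positive finite variance. This gives the order of $\operatorname{Var}(X_N)$. ∎
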